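\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Hsp}{\mathbf{H}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\isom}{\operatorname{Isom}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\euler}{\operatorname{eu}}
\newcommand{\pr}{\operatorname{pr}}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
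\newtheorem{setup}[theorem]{Setup}
\numberwithin{equation}{section}

\begin{document}

\title[Rigidity of surface groups below $L^1$]{Measure equivalence rigidity of surface groups below $L^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bader, Furman and Sauer proved that a finitely generated group which is $L^1$-measure equivalent to a cocompact lattice in $\isom(\Hsp^2)$ is such a lattice modulo a finite normal subgroup. We weaken the hypothesis. Among finitely presented groups, the conclusion holds for $\varphi$-integrable couplings if and only if $\int_1^\infty\varphi(t)t^{-2}\,dt$ diverges. Among all finitely generated groups it holds for $\varphi(t)=t/\sqrt{\log t}$. For one-ended groups it is enough that the cocycle into the lattice be integrable, and infinitely presented examples show that no sublinear moment of that cocycle alone is enough.
\end{abstract}

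\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

\subsection{Introduction}
Gromov's \emph{measure equivalence} \cite{gromov} compares countable groups through commuting actions on a measure space, as two lattices in one Lie group are compared through their actions on that group. Some groups are nearly determined by their measure equivalence class. Lattices of higher rank \cite{furman} and mapping class groups \cite{kida} are examples. Lattices in $G=\isom(\Hsp^2)$ behave in the opposite way: their class contains free groups, free products of amenable groups, and many others \cite{gab05,btw}.

Bader, Furman and Sauer \cite{BFS} found that rigidity returns when both cocycles of the coupling are integrable. Call a group \emph{standard} if it has a finite normal subgroup whose quotient is isomorphic to a cocompact lattice in $G$. The case $n=2$ of their main theorem on $\isom(\Hsp^n)$ says that the finitely generated groups $L^1$-measure equivalent to a cocompact lattice $\Gamma<G$ are exactly the standard ones. In this dimension some integrability is necessary: by an estimate of Shalom \cite{shalom}, $\Gamma$ is $L^p$-measure equivalent to a free group for every $p<1$ (see also \cite{dastessera}).

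This paper is about the range between these two results. We state the first theorem now and give the definitions below. A \emph{gauge} is an increasing concave function $\varphi:[0,\infty)\to[0,\infty)$ with $\varphi(0)=0$.

\begin{mthm}\label{T:threshold}
Let $\Gamma$ be a cocompact lattice in $G=\isom(\Hsp^2)$.
\begin{enumerate}
\item Let $\varphi$ be a gauge. All finitely presented groups that are $\varphi$-measure equivalent to $\Gamma$ are standard if and only if
\begin{equation}\label{e:dini}
\int_1^\infty\frac{\varphi(t)}{t^2}\,dt=\infty .
\end{equation}
\item For $\varphi(t)=t/\sqrt{\log(e+t)}$, all finitely generated groups that are $\varphi$-measure equivalent to $\Gamma$ are standard.
\end{enumerate}
\end{mthm}

So the threshold is not $L^1$. For finitely presented groups, rigidity holds at $t/\log t$ and fails at $t/(\log t)^{1+\epsilon}$. We also show that the condition on the cocycle leaving $\Gamma$ can be dropped from the theorem of \cite{BFS} if the unknown group has one end (Theorem~\ref{T:onesided}).

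General gauges were studied systematically by Delabie, Koivisto, Le~Ma\^itre and Tessera \cite{DKLMT}. For thresholds between amenable groups see also Correia \cite{correia} and Jiao \cite{jiao}. Hypotheses on only one cocycle appear in the work of Horbez and Huang on right-angled Artin groups \cite{HH} and in that of Bowen on free groups \cite{bowen}. Bowen also shows that integrable orbit equivalence preserves the space of ends. We know of no earlier rigidity theorem for surface groups under a hypothesis weaker than that of \cite{BFS}.

A coupling of $\Gamma$ with a group $\Lambda$ gives a random drawing of the Cayley graph of $\Lambda$ in $\Hsp^2$. Below $L^1$ a compact set may meet infinitely many edges of the drawing, and the subdivision theorem of \cite{sobolev}, on which \cite{BFS} relies, does not apply. But hyperbolic triangles have bounded area, so a generic point lies in only finitely many triangles. For finitely presented $\Lambda$, winding numbers about this point define a class in $H^2(\Lambda;\bbQ\Lambda)$. We show that a tail bound $o(1/t)$ makes the class independent of the point, and that the class is non-zero if $\Lambda$ has one end. Bowditch's characterization of surface groups \cite{bowditch}, itself based on winding numbers, then identifies $\Lambda$.

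For groups that are only finitely generated we follow the strategy of \cite{BFS}: we prove that a self-coupling of $\Gamma$ is taut and quote their reconstruction of $\Lambda$. The counting arguments use the mass transport method of \cite{haggstrom,BLPS}. The groups in our infinitely presented examples come from folding sequences of the kind introduced by Dunwoody \cite{dunwoody}.

\subsection{Basic notions}

\subsubsection{Couplings}
Let $\Gamma$ and $\Lambda$ be finitely generated groups with word lengths $|\cdot|$. A \emph{$(\Gamma,\Lambda)$-coupling} is a non-zero Lebesgue measure space $(\Omega,m)$ with commuting free measure-preserving actions of $\Gamma$ and $\Lambda$, together with fundamental domains $X$ for $\Lambda$ and $Y$ for $\Gamma$, both of finite measure. Then $\Gamma$ acts on $X\cong\Omega/\Lambda$ and $\Lambda$ acts on $Y\cong\Omega/\Gamma$, preserving measure. The cocycles
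\[
\alpha:\Gamma\times X\to\Lambda,\qquad \beta:\Lambda\times Y\to\Gamma
\]
are defined by $(\gamma,\alpha(\gamma,x))x\in X$ and $(\beta(\lambda,y),\lambda)y\in Y$.

Couplings can be composed, and their cocycles compose accordingly \cite[\S A.1]{BFS}. In particular, the quotient $\Omega\times_\Lambda\Omega^*$ of $\Omega\times\Omega$ by the diagonal action of $\Lambda$ is a $(\Gamma,\Gamma)$-coupling. One of its cocycles is
\begin{equation}\label{e:composite}
(\gamma,(x,y))\mapsto\beta(\alpha(\gamma,x),y),
\end{equation}
defined over $X\times Y$ with the product measure.

For a lattice $\Gamma<G$ we call a $(\Gamma,\Gamma)$-coupling $\Sigma$ \emph{taut} if there is an essentially unique measurable map $\Phi:\Sigma\to\Homeo(S^1)$ with $\Phi((\gamma_1,\gamma_2)z)=\gamma_1\Phi(z)\gamma_2^{-1}$. This is tautness relative to $\Homeo(S^1)$ in the terminology of \cite{BFS}.

\subsubsection{Integrability conditions}
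Let $c$ be one of the cocycles of a coupling, $S$ a finite symmetric generating set of its source, and $\bbP$ the normalized measure on its base. Put $\|c\|=\max_{s\in S}|c(s,\cdot)|$.

\begin{definition}
The cocycle $c$ is \emph{$\varphi$-integrable} if $\bbE\,\varphi(\|c\|)<\infty$, and \emph{thin} if
\[
\liminf_{t\to\infty}\ t\cdot\bbP(\|c\|>t)=0 .
\]
Its \emph{truncated mean} is $M_c(T)=1+\bbE\min(\|c\|,T)$. Two groups are \emph{$\varphi$-measure equivalent} if they have a coupling with both cocycles $\varphi$-integrable.
\end{definition}

Suppose that we change generating sets, or replace $\Gamma$ by a subgroup of finite index and $Y$ by a finite union of its translates. Then the new tail is at most $C\,\bbP(\|c\|>t/C)$ for some $C$ and all large $t$. So both properties persist, and $M_c$ grows by at most a constant factor.

\begin{lemma}\label{L:gauges}
Let $\varphi$ be a gauge, and put $\varphi_\theta(t)=t/(\log(e+t))^\theta$.
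\begin{enumerate}
\item If \eqref{e:dini} holds, every $\varphi$-integrable cocycle is thin. If it fails, every cocycle with tail $O(1/t)$ is $\varphi$-integrable.
\item If $\liminf_{T\to\infty} M_c(T)/\log T=0$, then $c$ is thin.
\item If $0<\theta\le1$ and $c$ is $\varphi_\theta$-integrable, then $M_c(T)=o((\log T)^\theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the identities
\[
\bbE\,\varphi(\|c\|)=\int_0^\infty\varphi'(t)\,\bbP(\|c\|>t)\,dt,\qquad
\int_{t_0}^\infty\frac{\varphi'(t)}{t}\,dt=\int_{t_0}^\infty\frac{\varphi(t)-\varphi(t_0)}{t^2}\,dt .
\]
Part (2) follows from $M_c(T)=1+\int_0^T\bbP(\|c\|>t)\,dt$. For (3), apply dominated convergence to $\min(t,T)/(\log(e+T))^\theta\le\varphi_\theta(t)$.
\end{proof}

\subsection{Statement of the main results}
In the following theorems $\Gamma$ is a cocompact lattice in $G$. Theorem~\ref{T:threshold} is a consequence of the first one.

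\begin{mthm}\label{T:twosided}
Let $\Lambda$ be finitely generated, and let $\alpha,\beta$ be the cocycles of a $(\Gamma,\Lambda)$-coupling. Each of the following conditions implies that $\Lambda$ is standard:
\begin{enumerate}
\item $\displaystyle\liminf_{T\to\infty}\frac{M_\alpha(T)M_\beta(T)}{\log T}=0$;
\item $\alpha$ is thin and $\beta$ is integrable;
\item $\alpha$ and $\beta$ are thin and $\Lambda$ is finitely presented.
\end{enumerate}
\end{mthm}

Condition (1) holds if $\alpha$ is $\varphi_\theta$-integrable and $\beta$ is $\varphi_{1-\theta}$-integrable for some $\theta\in[0,1]$. A free group has a coupling with $\Gamma$ in which $\beta$ is bounded and $\alpha$ has tail $O(1/t)$, so that $M_\alpha M_\beta=O(\log T)$; see Example~\ref{E:free}. Hence in none of the three conditions can the vanishing of the lower limit be replaced by boundedness.

The next theorem makes no assumption on $\alpha$.

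\begin{mthm}\label{T:onesided}
Let $\Lambda$ be finitely generated and one-ended, and let $\beta:\Lambda\times Y\to\Gamma$ be the cocycle of a $(\Gamma,\Lambda)$-coupling.
\begin{enumerate}
\item If $\beta$ is integrable, then $\Lambda$ is standard.
\item If $\beta$ is thin and $\Lambda$ is finitely presented, then $\Lambda$ is standard.
\end{enumerate}
\end{mthm}

The natural common generalization of these two statements is false, and the hypothesis of (1) is optimal.

\begin{mthm}\label{T:example}
For every gauge $\varphi$ with $\varphi(t)/t\to0$ there are a finitely generated one-ended group $\Lambda$ which is not standard, and a $(\Gamma,\Lambda)$-coupling in which $\beta$ is $\varphi$-integrable.
\end{mthm}

Theorem~\ref{T:twosided}(1) rests on the following statement, which is proved in \cite{BFS} for couplings with two integrable cocycles.

\begin{mthm}\label{T:taut}
A $(\Gamma,\Gamma)$-coupling is taut if one of its cocycles is thin. There is a $(\Gamma,\Gamma)$-coupling which is not taut and whose cocycles both have tail $O(1/t)$.
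\end{mthm}

\begin{remark}
Two questions remain open. First, we do not know whether Theorem~\ref{T:threshold}(1) holds for infinitely presented groups. For them we have only Theorem~\ref{T:twosided}(1) and (2), and Theorem~\ref{T:example} shows that a proof must use more about $\alpha$ than the one-endedness it implies. Second, we do not know whether integrability of $\alpha$ alone forces $\Lambda$ to be standard.
\end{remark}

\subsection{Organization of the paper}
Section~\ref{s:thin} contains the counting estimates for thin cocycles and shows that they preserve one-endedness. Section~\ref{s:boundary} lists what we use from \cite{BFS} and proves tautness of the self-coupling when $\beta$ is integrable and $\Lambda$ is one-ended. Section~\ref{s:winding} constructs the winding class. The examples are in Section~\ref{s:examples}, and the theorems above are deduced in Section~\ref{s:proofs}. The appendix collects facts on invariant random forests.

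\section{Thin cocycles}\label{s:thin}

In this section $\Gamma$ and $\Lambda$ are arbitrary non-amenable finitely generated groups, and $\Omega$ is a $(\Gamma,\Lambda)$-coupling.

\subsection{Couplings as random maps}
For $\omega\in\Omega$ define $f=f_\omega:\Lambda\to\Gamma$ by $(f_\omega(a),a)^{-1}\omega\in Y$. Then
\begin{equation}\label{e:equivariance}
f_{(\gamma,\lambda)\omega}(\lambda a)=\gamma f_\omega(a),
\end{equation}
and $f_y(a)=\beta(a^{-1},y)^{-1}$ for $y\in Y$. If $M:\Omega\times\Lambda\times\Gamma\to[0,\infty]$ is measurable and $\Gamma\times\Lambda$-invariant, then
\begin{equation}\label{e:MT}
\int_X\sum_{a\in\Lambda}M(x,a,1)\,dm(x)=\int_Y\sum_{\gamma\in\Gamma}M(y,1,\gamma)\,dm(y),
\end{equation}
because both sides equal $\int_\Omega M(\omega,1,1)\,dm$. Taking for $M$ the indicator of $f_\omega(a)=\gamma$ shows that $f_\omega$ has finite fibres almost surely.

A $\Lambda$-invariant property of $\omega$ is an event in $X\cong\Omega/\Lambda$. Its \emph{probability} refers to the normalized measure on $X$, which is $\Gamma$-invariant.

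Fix a finite symmetric generating set $S\ni1$ of $\Lambda$. An \emph{edge} is a pair $(a_0,a_1)$, and a \emph{triangle} is a triple $(a_0,a_1,a_2)$, of elements of $\Lambda$ with all $a_i^{-1}a_j\in S$. Given $\omega$ and $T\ge1$, an edge $(a,b)$ is \emph{$T$-short} if $|f(a)^{-1}f(b)|\le T$, and \emph{$T$-long} otherwise. It is \emph{$T$-exposed} if it is short and is a side of a triangle that has a long side. A \emph{$T$-cluster} is a connected component of the graph on $\Lambda$ formed by the $T$-short edges.

\subsection{Walls and clusters}
A set $\calW\subset\Gamma\times\Gamma$ is a \emph{wall} if, for some $C$, every pair $(u,v)$ lies in $\gamma\calW$ for at most $C(1+|u^{-1}v|)$ elements $\gamma\in\Gamma$. An edge $(a,b)$ \emph{crosses} $\calW$ if $(f(a),f(b))\in\calW$.

We need two examples. If $U\subset\Gamma$ has finite edge boundary, the pairs with exactly one entry in $U$ form a wall. If $\Gamma<G$ is a cocompact lattice, $o\in\Hsp^2$, and $Q\subset\Hsp^2$ is compact, the pairs $(u,v)$ for which the segment $[uo,vo]$ meets $Q$ form a wall.

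\begin{lemma}\label{L:walls}
Let $\calW$ be a wall. For every $T$, almost surely only finitely many $T$-short edges cross $\calW$. If $\beta$ is thin, there is a sequence $T_i\to\infty$, independent of $\calW$, such that the probability that some $T_i$-exposed edge crosses $\calW$ tends to $0$.
\end{lemma}

\begin{proof}
Apply \eqref{e:MT} to the number of short edges that start at $a$ and cross $\gamma\calW$. The right-hand side is at most $C|S|(1+T)m(Y)$, which gives the first claim.

Now count only exposed edges. If an edge starting at $1$ is exposed, some long edge starts at an element of $S$. By \eqref{e:equivariance} this happens on a subset of $Y$ of measure at most $|S|\,m\{\|\beta\|>T\}$. So the expected number of exposed edges crossing $\calW$ is $O(T\cdot\bbP(\|\beta\|>T))$.
\end{proof}

For the next lemma let $\Gamma\cup B$ be a metrizable compactification of $\Gamma$ to which the left action extends continuously. Assume that $B$ is infinite and that every proper closed subset of $B$ can be moved into every non-empty open subset. This holds for the circle at infinity of a cocompact lattice in $G$, and for the space of ends of a group with infinitely many ends.

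\begin{lemma}\label{L:clusters}
Let $J_1,J_2\subset B$ be non-empty and open. Almost surely, for all large $T$ there is a $T$-cluster whose image under $f$ accumulates both in $J_1$ and in $J_2$.
\end{lemma}

\begin{proof}
Let $Y_0\subset Y$ be the $\Lambda$-invariant set on which all $T$-clusters are finite for all $T$. Let $C$ be the $T$-cluster of $1$ and $\partial C$ the set of edges leaving it. Averaging over $C$, and using the invariance of the measure, gives
\[
\int_{Y_0}\frac{|\partial C|}{|C|}\,dm=\int_{Y_0}\#\{\text{edges of }\partial C\text{ starting at }1\}\,dm\le|S|\,m\{\|\beta\|>T\}.
\]
The right-hand side tends to $0$, while $|\partial C|/|C|$ is bounded below because $\Lambda$ is non-amenable. So $Y_0$ is null.

Let $L(\omega)\subset B$ be the set of accumulation points of images of $T$-clusters, for all integers $T$. It is almost surely non-empty, since $f$ has finite fibres. It is also $\Lambda$-invariant and $\Gamma$-equivariant. Choose $\gamma_1,\gamma_2,\dots$ so that the sets $\gamma_n(B\setminus J_1)$ are pairwise disjoint. The events $L\subset\gamma_n(B\setminus J_1)$ are disjoint and equally likely, hence null. So $L$ meets $J_1$ almost surely, and likewise $J_2$. Finally, any two clusters lie in a common $T$-cluster once $T$ is large.
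\end{proof}

\subsection{Ends}\label{ss:ends}
When $\Lambda$ is finitely presented, we always take $S$ so large that the $2$-complex $K$ formed by the edges and triangles is simply connected. Its rational chain groups are finitely generated free $\bbQ\Lambda$-modules and begin a resolution of $\bbQ$. Write $C^j_c$ for the finitely supported rational $j$-cochains on $K$. Then
\begin{equation}\label{e:H2}
H^2(\Lambda;\bbQ\Lambda)=\{w\in C^2_c: w\text{ vanishes on all finite $2$-cycles}\}\,/\,dC^1_c .
\end{equation}
This is a countable set on which $\Lambda$ acts by translation. If $\Lambda$ is one-ended, every cocycle in $C^1_c$ equals $du$ for a unique $u\in C^0_c$.

\begin{proposition}\label{P:ends}
If $\Lambda$ is finitely presented and one-ended and $\beta$ is thin, then $\Gamma$ is one-ended.
\end{proposition}

\begin{proof}
Otherwise $\Gamma$, being non-amenable, has infinitely many ends. Choose $U\subset\Gamma$ with finite edge boundary such that $U$ and its complement are infinite. Let $\sigma^T$ be the cochain that equals $d(1_U\circ f)$ on $T$-short edges and vanishes on $T$-long ones. By Lemma~\ref{L:walls} it has finite support.

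Suppose that no $T$-exposed edge crosses the wall of $U$. Then $\sigma^T$ vanishes on all three sides of every triangle that has a long side, so it is a cocycle. Write $\sigma^T=du$ with $u\in C^0_c$. The function $1_U\circ f-u$ is constant on each $T$-cluster. Hence no $T$-cluster has infinitely many vertices both in $f^{-1}(U)$ and outside it.

For $T=T_i$ this happens with probability tending to $1$. That contradicts Lemma~\ref{L:clusters} for the space of ends of $\Gamma$.
\end{proof}

\section{Boundary maps}\label{s:boundary}

\begin{setup}\label{setup}
In this section and the next, $\Gamma<G$ is a torsion-free cocompact lattice that preserves orientation. We fix $o\in\Hsp^2$ and identify $\Gamma$ with $\Gamma o$. The group $\Lambda$ is finitely generated and $\Omega$ is a $(\Gamma,\Lambda)$-coupling; in particular $\Lambda$ is non-amenable. We regard $f_\omega$ as a proper map $\Lambda\to\Hsp^2$, and send edges to geodesic segments and triangles to geodesic triangles. The circle $S^1=\partial\Hsp^2$ carries Lebesgue measure.
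\end{setup}

\subsection{Results of Bader, Furman and Sauer}
None of the following statements involves integrability.

\begin{theorem}[\cite{BFS}]\label{T:BFS}
Let $\Sigma$ be an ergodic $(\Gamma,\Gamma)$-coupling.
\begin{enumerate}
\item There is a measurable family of \emph{boundary maps} $h_z:S^1\to S^1$, $z\in\Sigma$, with $h_{(\gamma_1,\gamma_2)z}(\gamma_1\xi)=\gamma_2h_z(\xi)$. For almost all $(z,\xi,\eta)$ one has $h_z(\xi)\ne h_z(\eta)$.
\item Suppose that almost every $h_z$ preserves the cyclic order of almost all triples, or reverses that of almost all triples. Then $\Sigma$ is taut. Moreover, a coupling is taut if almost all of its ergodic components are.
\item Let $\sum_jn_j\tau_j$ be an integral combination of triples in $\Gamma$ that represents the fundamental class. With $Y$ and $f$ defined for $\Sigma$, and with signed areas, put
\[
\euler(\Sigma)=\frac1{m(Y)}\int_Y\sum_jn_j\area f_y(\tau_j)\,dm(y).
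\]
If $|\euler(\Sigma)|\ge\area(\Gamma\backslash\Hsp^2)$, then $\Sigma$ is taut.
\item If $\Omega\times_\Lambda\Omega^*$ is taut, there is a homomorphism $\Lambda\to G$ with finite kernel and discrete image.
\end{enumerate}
\end{theorem}

For (1) see Setup~3.1 and Lemma~3.6 of \cite{BFS}. For (2) see Propositions~3.2 and~5.1 and the proof of Lemma~A.5 there. The number in (3) is the Euler number of their Definition~4.4, with the bounded area class represented by triangles with vertices in $\Gamma o$. By their Theorem~4.8, $\euler(\Sigma)/\area(\Gamma\backslash\Hsp^2)$ is the mean orientation of the image of a positively oriented triple under the boundary map, so (3) follows from (2). Part (4) combines their Theorems~2.6 and~5.2.

A finitely generated discrete subgroup of $G$ that is not cocompact is virtually free. So in (4), if $\Lambda$ is one-ended, then it is standard.

\subsection{Comparing two drawings}

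\begin{proposition}\label{P:integrable}
If $\Lambda$ is one-ended and $\beta$ is integrable, then $\Omega\times_\Lambda\Omega^*$ is taut.
\end{proposition}

A point $z=(\omega_1,\omega_2)$ of $Z=\Omega\times\Omega$ gives two maps $f_i=f_{\omega_i}$, which we view as drawings of $\Lambda$ in two planes. We shall see that if their boundary circles were ordered incompatibly, a half-plane from each drawing would cut out an infinite subset of $\Lambda$ with finite boundary.

The group $\Gamma\times\Gamma\times\Lambda$ acts on $Z$, and $Z/\Lambda$ is the coupling in question. By Theorem~\ref{T:BFS}(2) we may replace $m\times m$ by an ergodic component. For almost every component, $Z/\Lambda$ is a coupling, the maps $f_i$ are almost surely proper, and $1+\|\beta\|(\omega_1)+\|\beta\|(\omega_2)$ is integrable over $Y\times Y$. Let $h=h_z$ be the boundary map from the first circle to the second, and $h'$ the one in the opposite direction. We do not assume that they are inverse to each other.

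Give the space $\mathcal G$ of geodesics its invariant Liouville measure. For a geodesic $\ell$ in the first plane and an integer $R\ge1$, let $N_R(\ell)$ be the set of those $a\in\Lambda$ for which
\begin{itemize}
\item $f_1(a)$ is within distance $R$ of $\ell$, or
\item the $f_1$-image of some edge starting at $a$ meets $\ell$.
\end{itemize}
Define $N'_R(\ell')$ in the same way for geodesics in the second plane. The next two lemmas also hold with the planes exchanged.

\begin{lemma}\label{L:mass}
Suppose that each $a\in N_R(\ell)$ distributes a mass of at most $1$ over $\Lambda$, by a measurable rule that is equivariant in $(z,\ell)$. Then for almost all $(z,\ell)$ every element of $\Lambda$ receives finite mass.
\end{lemma}

\begin{proof}
The group $\Lambda$ preserves the measure on $(Z\times\mathcal G)/(\Gamma\times\Gamma)\cong Y\times Y\times\mathcal G$. So the mass received by $1\in\Lambda$ and the mass sent by it have the same integral over this space. The latter is at most the measure of the set where $1\in N_R(\ell)$. The geodesics that meet a ball have finite measure, and the measure of those that meet a segment is proportional to its length. Since $\beta$ is integrable, the set has finite measure.
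\end{proof}

\begin{lemma}\label{L:accumulation}
For almost every $z$ and almost every geodesic $\ell$, with endpoints $\xi$ and $\eta$, the following hold.
\begin{enumerate}
\item For large $R$ the set $N_R(\ell)$ is infinite.
\item For every $R$ the set $f_2(N_R(\ell))$ accumulates at most at $h(\xi)$ and $h(\eta)$.
\item There is a sequence $a_n\in\Lambda$ with $f_1(a_n)\to\xi$ and $f_2(a_n)\to h(\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The geodesic flow of the first plane preserves a finite measure on the space $(Z\times T^1\Hsp^2)/(\Gamma\times\Gamma\times\Lambda)$. The distance from the base point to $f_1(\Lambda)$ is a finite function on this space. By Poincar\'e recurrence there is a sequence $a_n$ such that $f_1(a_n)$ tends to $\xi$ and stays at bounded distance from $\ell$. This proves (1).

For (2), let $\ell'$ be the geodesic joining $h(\xi)$ to $h(\eta)$, and let $\pr$ be the nearest point projection onto it. We may assume that $N_R(\ell)$ is non-empty. Take the least integer $r$ for which
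\[
N^0=\{b\in N_R(\ell):d(f_2(b),\ell')\le r\}
\]
is non-empty. The map $\pr\circ f_2$ is proper on $N^0$. Let each $a\in N_R(\ell)$ divide a unit mass equally among the $b\in N^0$ for which $\pr f_2(b)$ is closest to $\pr f_2(a)$.

The elements that project into a given bounded interval send all their mass to finitely many $b$. By Lemma~\ref{L:mass} there are only finitely many such elements. Thus $\pr\circ f_2$ is proper on $N_R(\ell)$, which gives (2).

For (3), choose generic $\eta_1,\eta_2$ with $h(\eta_1)\ne h(\eta_2)$, and let $\ell_j$ join $\xi$ to $\eta_j$. For large $R$ the sequence $a_n$ lies in $N_R(\ell_1)\cap N_R(\ell_2)$. By (2), $f_2(a_n)$ can accumulate only at $h(\xi)$.
\end{proof}

\begin{lemma}\label{L:arcs}
For almost every $z$ and almost every open arc $I'$ of the second circle, $h^{-1}(I')$ agrees up to a null set with an arc, possibly empty or the whole circle.
\end{lemma}

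\begin{proof}
Let $I$ and $I'$ be generic open arcs of the two circles, with endpoints $\xi,\eta$ and $\xi',\eta'$. Let $H,H'$ be the open half-planes over them, bounded by geodesics $\ell,\ell'$. We claim that
\begin{equation}\label{e:rectangle}
h(\xi),h(\eta)\notin\overline{I'}\ \text{ and }\ h'(\xi'),h'(\eta')\notin\overline I
\quad\Longrightarrow\quad I\cap h^{-1}(I')\text{ is null}.
\end{equation}
Put $U=f_1^{-1}(H)\cap f_2^{-1}(H')$. An edge leaving $U$ starts in $U\cap N_1(\ell)$ or in $U\cap N'_1(\ell')$. The first set is finite: its image under the proper map $f_2$ can accumulate only in $\overline{I'}\cap\{h(\xi),h(\eta)\}=\emptyset$, by Lemma~\ref{L:accumulation}(2). The second set is finite by symmetry. So $U$ has finite boundary.

The complement of $U$ is infinite by Lemma~\ref{L:accumulation}(3), and $\Lambda$ has one end, so $U$ is finite. By Lemma~\ref{L:accumulation}(3) again, almost no point of $I$ is mapped into $I'$. This proves \eqref{e:rectangle}.

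Fix a generic $I'$, put $E=h^{-1}(I')$, and let $J$ be one of the two components of $S^1\setminus\{h'(\xi'),h'(\eta')\}$. The fibres of $h$ are null. So by \eqref{e:rectangle}, for almost all $\xi,\eta\in J\setminus E$, almost every point of $J$ between them lies outside $E$. Hence $J\setminus E$ is an interval up to a null set. It follows that $E$ is a finite union of arcs up to a null set. Let $\partial E$ be its essential boundary.

Suppose that $|\partial E|\ge3$ for a set of $(z,I')$ of positive measure. The centres of the ideal triangles with vertices in $\partial E$ form a finite non-empty subset of the first plane, which depends equivariantly on $(z,\ell')$. Let every element of $N'_R(\ell')$ divide a unit mass equally among the finitely many $a\in\Lambda$ for which $f_1(a)$ is closest to this subset. For large $R$ the set $N'_R(\ell')$ is infinite, and this contradicts Lemma~\ref{L:mass}. So $|\partial E|\le2$.
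\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:integrable}]
Fix a generic $z$ and a countable dense family of arcs $I'$ to which Lemma~\ref{L:arcs} applies. Take a generic quadruple $\xi_1,\xi_2,\xi_3,\xi_4$ in cyclic order. Its images are distinct, and no arc of the family contains $h(\xi_1),h(\xi_3)$ while missing $h(\xi_2),h(\xi_4)$. So these two pairs separate each other. Thus $h$ preserves the separation relation on almost all quadruples.

Let $s(\xi_1,\xi_2,\xi_3)=\pm1$ record whether $h$ preserves the orientation of the triple. The function $s$ is symmetric, and preservation of separation says that $s(\xi_1,\xi_2,\xi_3)=s(\xi_1,\xi_2,\xi_4)$ almost everywhere. Hence $s$ is essentially constant, and Theorem~\ref{T:BFS}(2) applies.
\end{proof}

\section{The winding class}\label{s:winding}

We keep Setup~\ref{setup}, and assume that $\Lambda$ is finitely presented and $\beta$ is thin. Let $K$ be the complex of \S\ref{ss:ends}, let $(T_i)$ be the sequence of Lemma~\ref{L:walls}, and let $D\subset\Hsp^2$ be a bounded fundamental domain for $\Gamma$.

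\subsection{Independence of the point}
Let $p\in\Hsp^2$ lie on no geodesic through two points of $\Gamma o$. For a triangle $\tau$ of $K$, let $w_p(\tau)\in\{0,\pm1\}$ be the winding number of $f(\partial\tau)$ about $p$. The value of $w_p$ on a finite chain depends only on the boundary of the chain, so $w_p$ vanishes on finite $2$-cycles.

We have $\int_{\Hsp^2}|w_p(\tau)|\,dp\le\pi$. Apply \eqref{e:MT} to the sum of $\int_{\gamma D}|w_p(\tau)|\,dp$ over the triangles $\tau$ with first vertex $a$. This gives
\begin{equation}\label{e:finite}
\int_X\int_D\sum_\tau|w_p(\tau)|\,dp\,dm<\infty .
\end{equation}
So for almost every $p$, the cochain $w_p$ almost surely has finite support. Call such points \emph{generic}; they form a $\Gamma$-invariant set. By \eqref{e:H2}, a generic point defines a random class $[w_p]\in H^2(\Lambda;\bbQ\Lambda)$.

Let $\rho$ be a piecewise geodesic path that avoids $\Gamma o$ and runs between generic points $p$ and $q$. For an edge $e$, let $\sigma_\rho(e)$ be the intersection number of $\rho$ with $f(e)$, with the sign chosen so that
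\[
w_q-w_p=d\sigma_\rho .
\]
The cochain $\sigma_\rho$ may have infinite support. Let $\sigma^T_\rho$ agree with it on $T$-short edges and vanish on $T$-long ones. By Lemma~\ref{L:walls}, $\sigma^T_\rho\in C^1_c$ almost surely.

Call $\rho$ \emph{$T$-clean} if no triangle in the support of $w_p$ or $w_q$ has a $T$-long side, and no $T$-exposed edge has image meeting $\rho$. In that case
\begin{equation}\label{e:clean}
w_q-w_p=d\sigma^T_\rho .
\end{equation}
Indeed, truncation changes nothing on a triangle with three short sides, and both sides of \eqref{e:clean} vanish on every other triangle. The first condition for cleanness holds almost surely for all large $T$. Together with Lemma~\ref{L:walls} this gives
\begin{equation}\label{e:cleanprob}
\bbP(\rho\text{ is $T_i$-clean})\to1 .
\end{equation}

\begin{proposition}\label{P:class}
There is a measurable map $[w]:\Omega\to H^2(\Lambda;\bbQ\Lambda)$ such that $[w_p]=[w]$ almost surely for every generic $p$. It is $\Gamma$-invariant and $\Lambda$-equivariant, and almost surely its value has a finite $\Lambda$-orbit.
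\end{proposition}

\begin{proof}
By \eqref{e:clean} and \eqref{e:cleanprob}, $[w_p]=[w_q]$ almost surely. Invariance and equivariance then follow from \eqref{e:equivariance}. So $[w]$ descends to an equivariant map from $Y$ to a countable set. Fibres over points of one orbit have equal measure, and $m(Y)<\infty$. Hence a value taken with positive measure has finite orbit.
\end{proof}

\subsection{Non-vanishing}

\begin{proposition}\label{P:nonzero}
If $\Lambda$ is one-ended, then $[w]\ne0$ almost surely.
\end{proposition}

\begin{proof}
Suppose not. After restricting the coupling to an invariant subset we may assume that $[w]=0$ almost surely. We shall find a bi-infinite path in the plane such that no cluster goes far out on both sides of it, contrary to Lemma~\ref{L:clusters}. A fixed geodesic need not be clean along its whole length, so we look for the path by percolation on a tree.

Fix a generic $p$. For $x\in X$ choose measurably a cochain $c_p\in C^1_c$ with $dc_p=w_p$. Extend the choice to $\Omega$ by $\Lambda$-equivariance, and put $c_{\gamma p}(\omega)=c_p(\gamma^{-1}\omega)$. Then $dc_q=w_q$ for all $q\in\Gamma p$.

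Let $F<\Gamma$ be a Schottky group of rank two, with Cayley tree $\calT$. Map $\calT$ equivariantly to $\Hsp^2$, sending the vertex $\gamma$ to $\gamma p$ and the edges to piecewise geodesic paths that avoid $\Gamma o$. This map is a quasi-isometric embedding. Fix an edge $\rho_0$ of $\calT$. The limit sets of the two half-trees that it defines lie in disjoint closed arcs. Let $J_1,J_2$ be the two complementary open arcs.

Let $\rho$ be a $T$-clean edge of $\calT$, running from $q$ to $q'$. By \eqref{e:clean}, the cochain $\sigma^T_\rho+c_q-c_{q'}\in C^1_c$ is a cocycle. Since $\Lambda$ has one end,
\begin{equation}\label{e:primitive}
\sigma^T_\rho+c_q-c_{q'}=du_\rho
\end{equation}
for a unique $u_\rho\in C^0_c$. Call $\rho$ \emph{open} if it is $T$-clean and $f$ maps the supports of $u_\rho$, $c_q$ and $c_{q'}$ into the $R$-neighbourhood of $\rho$. The open edges form an $F$-invariant random subgraph of $\calT$.

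Choose $T=T_i$ so large that each edge is clean with probability greater than $0.99$, and that, with probability greater than $1/2$, some $T$-cluster accumulates in both $J_1$ and $J_2$. This is possible by \eqref{e:cleanprob} and Lemma~\ref{L:clusters}. Then choose $R$ so that each edge is open with probability greater than $0.98$. By Lemma~\ref{L:pruning}, with probability at least $0.92$ the edge $\rho_0$ lies on a bi-infinite geodesic $(\rho_n)_{n\in\bbZ}$ of $\calT$ made of open edges. Fix $\omega$ for which both the cluster and this geodesic exist.

The paths $\rho_n$ form a proper path $\ell$ at bounded distance from a hyperbolic geodesic $\ell_0$, and $\ell_0$ separates $J_1$ from $J_2$. Intersection numbers with $\ell$ define a function $\chi:\Gamma o\to\bbZ$ with
\[
d(\chi\circ f)=\sum_n\sigma_{\rho_n}.
\]
Far from $\ell_0$, the function $\chi$ is constant on each side, and the two values differ by $1$.

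By openness, the sum $u=\sum_nu_{\rho_n}$ is locally finite, and $u(a)=0$ whenever $f(a)$ is far from $\ell_0$. Sum \eqref{e:primitive} over $n$. The terms $c_q$ telescope, and on any given edge of $K$ they vanish for large $|n|$. Therefore $du=\sum_n\sigma^T_{\rho_n}$, and $\chi\circ f-u$ is constant on every $T$-cluster. But on a cluster that accumulates in both $J_1$ and $J_2$ this function takes two different values. This is the desired contradiction.
\end{proof}

\section{Examples}\label{s:examples}

In this section $\Gamma$ is any cocompact lattice in $G$.

\subsection{Free lattices}
The following couplings are well known; compare \cite[Theorem~3.6]{shalom} and the introduction of \cite{BFS}.

\begin{example}\label{E:free}
Let $F<G$ be the fundamental group of the thrice-punctured sphere, and regard $G$ as a $(\Gamma,F)$-coupling. Take $Y$ relatively compact, so that $\|\beta\|$ is bounded. Take $X$ to be the set of elements lying over an ideal quadrilateral that is a fundamental domain for $F$. The points at depth more than $r$ in the cusps have measure $O(e^{-r})$. A segment of bounded length starting at depth $r$ crosses $O(e^r)$ sides of the tiling. Hence $\alpha$ has tail $O(1/t)$. The group $F$ is finitely presented and not standard.
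\end{example}

\begin{example}\label{E:twist}
Let $\tau$ be an automorphism of $F$ that sends a parabolic element to a hyperbolic one. Let $\Sigma$ be the quotient of $G\times G$ by the graph of $\tau$. As a $(\Gamma,\Gamma)$-coupling, $\Sigma$ has cocycles of the form $\beta(\tau^{\pm1}(\alpha(\gamma,x)),y)$, with $\alpha,\beta$ as in Example~\ref{E:free}. Both have tail $O(1/t)$.

If $\Sigma$ were taut, the equivariant map $\Sigma\to\Homeo(S^1)$ would be $G\times G$-equivariant \cite[Lemma~A.8(4)]{BFS}. As $\Sigma$ is homogeneous, $\tau$ would then be realized by conjugation in $\Homeo(S^1)$. This is impossible, because conjugation preserves the number of fixed points.
\end{example}

\subsection{Limits of virtually free groups}
Let $\pi:V\to V'$ be an epimorphism of countable groups. A \emph{stationary section} of $\pi$ is a random map $\theta:V'\to V$ with $\pi\circ\theta=\mathrm{id}$ such that, for every $g\in V'$, the map $a\mapsto\theta(g)^{-1}\theta(ga)$ has the same law as $\theta$. In particular $\theta(1)=1$. A composition of two independent stationary sections is stationary, as one sees by conditioning on the one applied first.

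Let $\calV$ be the class of non-amenable groups $V$, given with a decomposition
\[
V=A_0*_{C_1}A_1*_{C_2}\cdots*_{C_k}A_k ,
\]
such that the $A_j$ are finite $2$-groups, each $C_j$ is a proper subgroup of both its neighbours, and $V$ has a torsion-free normal subgroup $V^0$ whose index is a power of $2$.

\begin{lemma}\label{L:fold}
Let $V\in\calV$ be equipped with a word length, and let $C$ be one of its edge groups. There is a constant $\kappa$ such that, for every sufficiently large power $n$ of $2$, there are an epimorphism $\pi:V\to V'\in\calV$ and a stationary section $\theta$ of $\pi$ with the following properties.
\begin{enumerate}
\item The map $\pi$ is injective on finite subgroups. The edge groups of $V'$ are those of $V$, with $C$ replaced by at most two groups of order $2|C|$.
\item For all $v\in V$ we have $\bbP(\theta\pi(v)\ne v)\le\kappa|v|/n$ and $|\theta\pi(v)|\le\kappa n|v|$.
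\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ and $B$ be the neighbours of $C$. As they are $2$-groups, there are subgroups $A'\le A$ and $B'\le B$ that contain $C$ with index $2$. The group $D=A'*_CB'$ has two ends, and we can refine the decomposition of $V$ by writing
\begin{equation}\label{e:refine}
A*_CB=A*_{A'}D*_{B'}B .
\end{equation}
The normal subgroup $D\cap V^0$ of $D$ is infinite cyclic. Let $t$ generate it, put $N=\langle t^n\rangle$, and let $V'$ be the quotient of $V$ by the normal closure of $N$.

The group $V'$ has the refined decomposition with $D$ replaced by the finite $2$-group $D/N$. Contract the edge $A'$ if $A'=A$, and the edge $B'$ if $B'=B$. This gives (1). The Euler characteristic of $V'$ exceeds that of $V$ by $1/|D/N|$. So it is negative, and $V'$ is non-amenable, for large $n$.

The image of $V^0$ acts on the Bass--Serre tree of $V'$ with trivial edge stabilizers, and its vertex stabilizers are trivial or cyclic of order $n$. It is therefore a free product of finitely many cyclic groups of order $n$ or $\infty$. The kernel of its largest abelian quotient of exponent dividing $n$ is torsion-free, normal in $V'$, and of index a power of $2$. Thus $V'\in\calV$.

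Let $\calY$ be the Bass--Serre tree of the original decomposition of $V$. The group $D$ preserves a line in $\calY$, and each edge of type $C$ lies on exactly one translate of this line. Replace each such line by a star, that is, by a new vertex joined to all vertices of the line. The result is the tree of the refined decomposition, and its quotient by $\ker\pi$ is the tree of $V'$ before the contractions. Consequently the graph $\calY'=\calY/\ker\pi$ is obtained from a tree by replacing stars with cycles. Each cycle has length $k=[D:N]/|C|$, which is a fixed multiple of $n$.

Delete from each cycle one uniformly chosen edge, independently. What remains is a $V'$-invariant random spanning tree of $\calY'$. The group $\ker\pi\le V^0$ acts freely on $\calY$, so this tree has a unique lift through a chosen vertex $v_0\in\calY$. Let $\theta(a)$ be the unique element of $\pi^{-1}(a)$ for which $\theta(a)v_0$ lies in the lift. Invariance of the random tree makes $\theta$ stationary.

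The geodesic from $v_0$ to $vv_0$ has length $O(|v|)$. If its projection contains no deleted edge, then $\theta\pi(v)=v$. Each edge is deleted with probability at most $1/k$, and a deleted edge can be bypassed along the remaining $k-1$ edges of its cycle. Since the orbit map $V\to\calY$ is a quasi-isometry, (2) follows.
\end{proof}

Let $W=\bbZ/2*\bbZ/2*\bbZ/2$, with its standard generators $s_1,s_2,s_3$. It belongs to $\calV$, and its Cayley graph is the trivalent tree. We use the same letters for the images of the $s_j$ in quotients of $W$, and measure word length with respect to them.

\begin{proposition}\label{P:group}
Let $\varphi$ be a gauge with $\varphi(t)/t\to0$. There are a one-ended quotient $\Lambda$ of $W$, with finite subgroups of unbounded order, and a stationary section $\Theta:\Lambda\to W$ such that
\[
\bbP(\Theta(s_j)\ne s_j)\le\tfrac1{10},\qquad \bbE\,\varphi(|\Theta(s_j)|)<\infty\qquad(j=1,2,3).
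\]
\end{proposition}

\begin{proof}
Start with $V_0=W$ and $\Theta_0=\mathrm{id}$. Suppose that we have a quotient $\pi_i:W\to V_i\in\calV$, with a stationary section $\Theta_i$ satisfying $|\Theta_i(v)|\le L_i|v|$ for a constant $L_i$. Apply Lemma~\ref{L:fold} to an edge group of $V_i$ of least order. Let $\kappa_i$ be the constant, and choose $n_i$ so large that
\[
\frac{\kappa_i}{n_i}\le\frac{2^{-i}}{20},\qquad
\frac{\kappa_i}{n_i}\,\varphi(L_i\kappa_in_i)\le2^{-i}.
\]
We obtain $V_{i+1}$ and a section $\theta_i$, which we take independent of the earlier ones. Put $\Theta_{i+1}=\Theta_i\circ\theta_i$ and $L_{i+1}=L_i\kappa_in_i$. For $v\in W$ and $j=1,2,3$ we then have
\begin{gather*}
\bbP\bigl(\Theta_{i+1}\pi_{i+1}(v)\ne\Theta_i\pi_i(v)\bigr)\le2^{-i}|v|/20,\\
\bbE\,\varphi(|\Theta_{i+1}(s_j)|)\le\bbE\,\varphi(|\Theta_i(s_j)|)+2^{-i}.
\end{gather*}

Let $\Lambda$ be the direct limit of the $V_i$. By the Borel--Cantelli lemma, $\Theta_i\pi_i(v)$ is almost surely eventually constant. Its limit depends only on the image of $v$ in $\Lambda$. This defines a stationary section $\Theta$, and the required bounds follow by summation and Fatou's lemma.

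The least order of an edge group of $V_i$ tends to infinity, and all these groups embed in $\Lambda$. In particular $\Lambda$ is infinite. Suppose that $\Lambda$ splits over a finite subgroup, and consider its action on the associated tree. For large $i$, no edge group of $V_i$ fixes an edge, so each fixes exactly one vertex. The finite vertex groups next to it must fix the same vertex. Hence all vertex groups of $V_i$ have a common fixed point. They generate $\Lambda$, so the splitting is trivial. By Stallings' theorem \cite{stallings}, $\Lambda$ has one end.
\end{proof}

The image of $\Theta$ is too sparse in $W$ to define a coupling directly. We obtain one by passing to its convex hull.

\begin{proposition}\label{P:hull}
For $\Lambda$ and $\varphi$ as in Proposition~\ref{P:group}, there is a $(W,\Lambda)$-coupling whose cocycle from $\Lambda$ to $W$ is $\varphi$-integrable.
\end{proposition}

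\begin{proof}
Consider the edges $\{a,as_j\}$ of $\Lambda$ for which $\Theta(as_j)=\Theta(a)s_j$. The map $\Theta$ embeds the graph they form in the Cayley tree of $W$. So this graph is an invariant random forest, and its expected degree is at least $2.7$. By Theorem~\ref{T:forests}(1), the limit set of $\Theta(\Lambda)$ is uncountable with positive probability. We condition on this invariant event.

Let $H$ be the convex hull of $\Theta(\Lambda)$ in the Cayley tree of $W$. The geodesics joining condensation points of the limit set form a subtree of $H$, which is a subdivision of a trivalent tree $\calT$. Every vertex of $\calT$ is a branch point of $H$.

Give the elements of $\Lambda$ independent uniform labels in $[0,1]$. Assign each vertex $u$ of $H$ to the $a\in\Lambda$ for which $\Theta(a)$ is closest to $u$, breaking ties by the smallest label. The resulting cells are subtrees. Contracting them gives an invariant random spanning tree on $\Lambda$, whose expected degree is at most $6$ by Theorem~\ref{T:forests}(2).

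Suppose that the cell of $1$ contains $k\ge1$ branch points of $H$. The finite subtree that they span has at least $k$ outgoing edges in $H$ that point away from $\Theta(1)$. Each of them leads to another point of $\Theta(\Lambda)$, and so to a separate exit from the cell. Therefore the expected number of vertices of $\calT$ in the cell of $1$ is at most $6$.

Choose a uniformly random proper colouring of the edges of $\calT$ by $s_1,s_2,s_3$. Let $Y$ be the probability space of all the data: the section, the labels and the colouring. Let $\Omega$ be the space of pairs $(y,u)$, with $y\in Y$ and $u$ a vertex of $\calT$, with counting measure on the fibres. The group $\Lambda$ acts on $\Omega$ by re-rooting: $g^{-1}$ replaces $\Theta$ by $\Theta(g)^{-1}\Theta(g\,\cdot)$ and $u$ by $\Theta(g)^{-1}u$, and carries the labels and colours along. The group $W$ acts by moving $u$ along the coloured edges. These actions commute and preserve the measure.

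The pairs with $u$ in the cell of $1$ form a fundamental domain for $\Lambda$, which has finite measure by the estimate above. Let $r(a)$ be the vertex $u$ of $\calT$ closest to $\Theta(a)$, with ties broken by the lexicographic order on $\Theta(a)^{-1}u$. The pairs $(y,r(1))$ form a fundamental domain for $W$, of measure $1$. The value of the corresponding cocycle at $s_j$ has length
\[
d_\calT(r(1),r(s_j))\le|\Theta(s_j)|+2 ,
\]
so the cocycle is $\varphi$-integrable.
\end{proof}

\section{Proofs of the main results}\label{s:proofs}

For the positive statements we may replace $\Gamma$ by a subgroup of finite index, and so assume Setup~\ref{setup}. The hypotheses on the cocycles persist. Tautness passes from the subgroup back to $\Gamma$ by \cite[Proposition~2.3 and Lemma~A.8]{BFS}.

\subsection{Tautness: Theorem~\ref{T:taut}}
Let $\Sigma$ be a $(\Gamma,\Gamma)$-coupling with a thin cocycle. By Fatou's lemma the cocycle is thin on almost every ergodic component. So by Theorem~\ref{T:BFS}(2) we may assume that $\Sigma$ is ergodic.

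Apply Section~\ref{s:winding} with $\Lambda=\Gamma$, and with $S$ so large that the fundamental class is represented by an integral combination $\sum_jn_j\tau_j$ of triangles of $K$. By Poincar\'e duality, evaluation on the locally finite cycle $\sum_{\lambda,j}n_j\lambda\tau_j$ is an isomorphism $H^2(\Gamma;\bbQ\Gamma)\to\bbQ$. By Proposition~\ref{P:class} and ergodicity, the integer
\[
k=\sum_{\lambda,j}n_jw_p(\lambda\tau_j)
\]
is the same for almost all $\omega$ and $p$. By Proposition~\ref{P:nonzero} it is not zero.

The signed area of $f(\tau)$ is $\int_{\Hsp^2}w_p(\tau)\,dp$. In view of \eqref{e:finite} we may apply \eqref{e:MT} to the signed function $\sum_jn_j\int_{\gamma D}w_p(a\tau_j)\,dp$. The result is
\[
k\cdot m(X)\cdot\area(\Gamma\backslash\Hsp^2)=m(Y)\cdot\euler(\Sigma).
\]
The first $\ell^2$-Betti number of $\Gamma$ is positive and finite, so Gaboriau's proportionality theorem \cite{gab02} gives $m(X)=m(Y)$. Hence $|\euler(\Sigma)|\ge\area(\Gamma\backslash\Hsp^2)$, and $\Sigma$ is taut by Theorem~\ref{T:BFS}(3). The second assertion of the theorem is Example~\ref{E:twist}. \qed

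\subsection{One cocycle: Theorems~\ref{T:onesided} and~\ref{T:example}}
Part (1) of Theorem~\ref{T:onesided} follows from Proposition~\ref{P:integrable} and Theorem~\ref{T:BFS}(4), since $\Lambda$ is one-ended.

For part (2) we use Bowditch's theorem \cite{bowditch}: if a group $\Lambda_0$ is of type $FP_2$ over a field $\mathbb F$, and $H^2(\Lambda_0;\mathbb F\Lambda_0)$ has a one-dimensional $\Lambda_0$-invariant subspace, then $\Lambda_0$ is virtually the fundamental group of a closed surface.

By Propositions~\ref{P:class} and~\ref{P:nonzero}, some non-zero class in $H^2(\Lambda;\bbQ\Lambda)$ is fixed by a subgroup $\Lambda_0$ of finite index. The description \eqref{e:H2} applies to $\Lambda_0$ with the same complex $K$, so this is also a fixed class in $H^2(\Lambda_0;\bbQ\Lambda_0)$. Thus $\Lambda$ is virtually the fundamental group of a closed surface. The surface is hyperbolic, because $\Lambda$ is non-amenable. So $\Lambda$ is a hyperbolic group whose boundary is a circle, and it is standard by the convergence group theorem \cite{gabai,casson}.

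For Theorem~\ref{T:example}, take the group $\Lambda$ of Proposition~\ref{P:group}. It is one-ended, and it is not standard because its finite subgroups have unbounded order. Realize $W$ as the lattice in $G$ generated by the reflections in the sides of an ideal triangle. Then $G$ is a $(\Gamma,W)$-coupling whose cocycle from $W$ to $\Gamma$ is bounded on generators. Compose it with the coupling of Proposition~\ref{P:hull}. The resulting cocycle from $\Lambda$ to $\Gamma$ is $\varphi$-integrable. \qed

\subsection{Two cocycles: Theorems~\ref{T:twosided} and~\ref{T:threshold}}
In all three cases of Theorem~\ref{T:twosided} the cocycle $\alpha$ is thin; in case (1) this follows from $M_\beta\ge1$ and Lemma~\ref{L:gauges}(2). Proposition~\ref{P:ends}, with the two groups exchanged, shows that $\Lambda$ is one-ended. Cases (2) and (3) now follow from Theorem~\ref{T:onesided}.

In case (1), write $\lambda\in\Lambda$ as a shortest product of generators. The cocycle identity, the subadditivity of $t\mapsto\min(t,T)$, and the invariance of the measure on $Y$ give
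\[
\bbE\min(|\beta(\lambda,\cdot)|,T)\le\min\bigl(|\lambda|\,M_\beta(T),T\bigr)\le M_\beta(T)\min(|\lambda|,T).
\]
Put $\lambda=\alpha(\gamma,x)$, integrate over $x$, and sum over the generators $\gamma$ of $\Gamma$. For the cocycle $c$ in \eqref{e:composite} this yields $M_c(T)=O(M_\alpha(T)M_\beta(T))$. By Lemma~\ref{L:gauges}(2), $c$ is thin. So $\Omega\times_\Lambda\Omega^*$ is taut by Theorem~\ref{T:taut}. As $\Lambda$ is one-ended, it is standard by Theorem~\ref{T:BFS}(4). This proves Theorem~\ref{T:twosided}.

Finally we deduce Theorem~\ref{T:threshold}. If \eqref{e:dini} holds, then $\varphi$-integrable cocycles are thin by Lemma~\ref{L:gauges}(1), and Theorem~\ref{T:twosided}(3) applies. If \eqref{e:dini} fails, the same lemma and Example~\ref{E:free} show that a free group is $\varphi$-measure equivalent to $\Gamma$. This proves part (1). For part (2), Lemma~\ref{L:gauges}(3) with $\theta=1/2$ gives $M_\alpha(T)M_\beta(T)=o(\log T)$, and Theorem~\ref{T:twosided}(1) applies. \qed

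\appendix
\section{Invariant random forests}

The following lemma is a form of a theorem of H\"aggstr\"om \cite{haggstrom}. We include the proof in order to have an explicit constant.

\begin{lemma}\label{L:pruning}
Consider an invariant random subgraph of the Cayley tree of a free group of rank two, in which each edge is absent with probability at most $\eta$. Then each edge lies on a bi-infinite geodesic of the subgraph with probability at least $1-4\eta$.
\end{lemma}

\begin{proof}
Delete all edges that have an endpoint of degree one, and repeat this indefinitely. In the limit no vertex has degree one, so every surviving edge lies on a bi-infinite geodesic. Charge each deleted edge to its endpoint of degree one, or half to each if there are two. A vertex is charged at most once, and is isolated afterwards.

Let $q$ be the sum, over the two orbits of edges, of the probability that an edge of the orbit is absent in the limit. Let $\delta$ be the probability that a given vertex is isolated in the limit. By invariance, the charging gives $q\le2\eta+\delta$. The expected number of absent edges at a vertex is $2q$, so $4\delta\le2q$. Hence $q\le4\eta$.
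\end{proof}

\begin{theorem}\label{T:forests}
Let $\Lambda$ be a group generated by $k$ elements, and consider random graphs with vertex set $\Lambda$ whose law is invariant under left translation.
\begin{enumerate}
\item If such a graph is a forest of finite expected degree greater than $2$, then with positive probability it has a component with uncountably many ends.
\item If such a graph is a tree, then its expected degree is at most $2k$.
\end{enumerate}
\end{theorem}

For (1) see \cite{BLPS} and \cite[\S6]{AL}. Part (2) follows from Gaboriau's theorem that a treeing realizes the cost of an equivalence relation \cite{gab00}, since a free action of $\Lambda$ has cost at most $k$.

\end{document}
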